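# Resummation of the Mean Escape Time for Irreversible Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The mean time for weak noise to drive a system out of a metastable state has an asymptotic expansion. Its first term is the Eyring formula, corrected by a frequency factor when detailed balance is absent. We prove that for analytic drift fields, in any dimension, this expansion determines the escape time to exponential accuracy. Its Borel transform converges, and continues analytically along the positive axis up to a threshold given by the actions of classical trajectories. The Laplace integral of the Borel transform reproduces the escape time, with a relative error whose exponent can be taken arbitrarily close to that threshold. Neither detailed balance nor smoothness of the quasipotential is assumed. In the Maier–Stein model with $0\le\alpha<4$, the threshold is the entire barrier height. In general it cannot be raised.

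## I. Introduction

Weak random perturbations eventually drive a dynamical system out of a locally stable state. How long this takes is a basic question in chemical kinetics, population biology and engineering, where the dynamics often lack detailed balance. We consider the overdamped model
$$dx=u(x)\,dt+\epsilon^{1/2}dw,\qquad x\in\mathbb R^n,\tag{1}$$
in which escape from a sink $S$ takes place over a saddle $H$. (A constant anisotropic diffusion tensor is removed by a linear change of coordinates.) The mean first passage time (MFPT) is expected to satisfy
$$\tau\sim e^{W/\epsilon}\,(t_0+t_1\epsilon+t_2\epsilon^2+\cdots),\tag{2}$$
where $W$ is the Wentzell–Freidlin action [2] of the most probable escape path (MPEP).

For gradient drifts $t_0$ is given by the Eyring formula, and both this formula and complete expansions of the rates have been proved [3,4]. There are similar theorems for irreversible systems with a Gibbs stationary measure [5]. Without such a measure, Maier and Stein [1] found by matched asymptotics that $t_0$ contains a frequency factor $K(0)$, obtained by integrating a Riccati equation and a transport equation along the MPEP. They treated symmetric planar drifts. Bouchet and Reygner [6] gave a formal derivation in any dimension.

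Proofs in the non-Gibbsian case are recent. Le Peutrec, Michel and Nectoux [7] treated noncharacteristic boundaries. Nectoux [8] treated passage over a saddle in a double well, with relative error $o(1)$. Both papers assume a smooth decomposition $u=-\nabla f+l$ with $l\cdot\nabla f=0$. This is a smoothness assumption on the quasipotential, which is generically not smooth at the saddle [9].

Even the complete expansion (2) is only an asymptotic statement, and the series already diverges in one dimension. Resummation has been studied there [11], but we know of no result in the literature for multidimensional irreversible systems. We prove that for analytic $u$,
$$\tau=e^{W/\epsilon}\left[\frac1\epsilon\int_0^Ae^{-s/\epsilon}B(s)\,ds+O(e^{-A/\epsilon})\right],\qquad B(s)=\sum_{j\ge0}\frac{t_j}{j!}s^j,\tag{3}$$
for every $A$ below an explicit threshold $A_*>0$. Here $B$ is continued analytically along the real axis. No decomposition of $u$ is needed, and the quasipotential may have caustics.

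Our method replaces $1/\epsilon$ by $\partial_s$, which turns the backward equation into a wave equation. This idea goes back to Balian and Bloch, and to Voros [12]. The relation between its singularities and classical actions is analogous to the Poisson relation for the wave trace [13]. The main difficulty is that the wave equation degenerates at the zeros of $u$, where the usual energy estimate fails. We use instead an estimate on high derivatives near a sink, in the spirit of [15], and patch local inverses together, in the spirit of [16].

Section II states and proves the result. Section III recovers the frequency factor and treats the model of Ref. [1]. Section IV shows that the threshold is sharp, and conclusions appear in Section V.

## II. The Analysis

### A. Hypotheses and main result

Let $D$ be a bounded domain with smooth boundary, and let $u$ be real analytic near $\bar D$. The mean exit time $T(x)$ from $D$ solves $LT=-1$, $T|_{\partial D}=0$, where $L=\frac\epsilon2\Delta+u\cdot\nabla$. Put $\tau=T(S)$ and $z=1/\epsilon$.

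The Wentzell–Freidlin Hamiltonian is $\mathcal H(x,p)=\frac12|p|^2+u\cdot p$. At zero energy, $|p|\le2|u|$. An *orbit* is a nonconstant zero-energy trajectory over $D$, and its action is $\frac12\int|p|^2dt$. An *instanton* is an orbit from $S$ to $H$, and a *loop* is an orbit from $H$ to $H$.

Let $d(x,y)$ be the infimum of $\frac12\int|\dot x-u|^2dt$ over paths in $\bar D$ from $x$ to $y$. Set
$$W=d(S,H),\qquad R=\min_{y\in\partial D}\,[d(S,y)+d(y,S)].$$
We assume the following.

**(H1)** The only zeros of $u$ in $\bar D$ are a hyperbolic sink $S\in D$ and a hyperbolic saddle $H\in D$ with one unstable direction. One branch of the unstable manifold of $H$ runs to $S$ inside $D$. No other nonconstant integral curve stays in $\bar D$ for all $t\in\mathbb R$.

**(H2)** $R>W$.

**(H3)** The instantons of action $W$ (the MPEPs) are finite in number and nondegenerate. That is, along each of them, every solution of the linearized Hamilton equations that decays at both ends is a multiple of $(\dot x,\dot p)$.

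With $\inf\emptyset=\infty$, define
$$A_0=\min\{W,\ R-W,\ \inf(\text{actions of loops})\},$$
$$A_1=\inf\{I-W:\ I>W\text{ is the action of an instanton}\},\qquad A_*=\min(A_0,A_1).$$

**Theorem 1.** *Under (H1)–(H3), $A_*>0$, and $\tau$ has an expansion (2) with $t_0>0$ and $|t_j|\le C^{j+1}j!$. The function $B$ continues analytically to a complex neighborhood of $[0,A_*)$. Formula (3) holds for every $A\in(0,A_*)$. It also holds with $T(x)$ in place of $\tau$ if $d(x,\partial D)>A$.*

We work with the rate $k=1/\tau$ and the function $h=1-T/\tau$, which satisfy
$$Lh=k,\qquad h(S)=0,\qquad h|_{\partial D}=1.\tag{4}$$
Below, $C$ denotes large constants and $\delta,\eta$ small positive ones.

We use the standard properties of $d$ [2]. It is Lipschitz and obeys the triangle inequality. Its infimum is attained on a path, possibly broken at zeros of $u$. In particular, $d(x,y)=0$ only if a chain of integral curves in $\bar D$ leads from $x$ to $y$.

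### B. Classical mechanics

Let $U=d(\cdot,H)$, and let $\lambda$ be the unstable eigenvalue at $H$. Let $\Gamma$ be the open set of points that flow to $S$ inside $D$.

**Lemma 1.**

*(a) Near $H$, $U=\ell^2/2$, where $\ell$ is analytic, $|\nabla\ell(H)|^2=2\lambda$, and $u\cdot\nabla\ell=\frac12\ell|\nabla\ell|^2$. The local stable manifold of $(H,0)$ is $p=-\nabla U$. Moreover $d(\cdot,\partial D)=U$ where $\ell\le0$, and $d(\cdot,S)=U$ where $\ell\ge0$.*

*(b) MPEPs exist and lie in $\Gamma$. On $\Gamma$, $d(S,x)+d(x,\partial D)\ge W$, with equality only at $S$ and on the MPEPs.*

*(c) Near $S$ and along each MPEP, the unstable manifold of $(S,0)$ is an analytic graph $p=\nabla V$, with $V(S)=0$ and $V\ge d(S,\cdot)$. At points of an MPEP near $H$, we have $V+U=W$, and $\nabla^2(V+U)\ge0$ has kernel $\mathbb R\dot x$.*

*(d) $A_*>0$.*

*Proof.* (a) Put $H$ at the origin, and let $\nu$ be a unit left eigenvector of $Du(H)$ for $\lambda$. The stable subspace of the linearized Hamiltonian flow is $p=-2\lambda(\nu\cdot x)\nu$. The stable manifold is analytic and Lagrangian. It is therefore a graph $p=-\nabla U_0$, with $U_0=\lambda(\nu\cdot x)^2+O(|x|^3)$.

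Both $U_0$ and $\nabla U_0$ vanish on the local stable manifold of $u$, which is an analytic hypersurface. Hence $U_0=\ell^2/2$, and $\mathcal H=0$ gives the equation for $\ell$. We take $\ell<0$ on the unstable branch that runs to $S$.

In a small ball about $H$,
$$\tfrac12|\dot x-u|^2=\tfrac12|\dot x-u+\nabla U_0|^2-dU_0/dt.$$
So $U\le U_0$, and a path from $x$ that reaches $\{\ell=0\}$ inside the ball costs at least $U_0(x)$.

Let $x$ be close to $H$, and consider a path that leaves the ball before reaching $\{\ell=0\}$. This costs a fixed amount, unless the exit is near the unstable branch on the side of $x$. From the branch with $\ell<0$ it costs a fixed amount to reach $\partial D$, and from the other it costs a fixed amount to reach $S$. Hence $d(x,\partial D)\ge U_0$ if $\ell\le0$, and $d(x,S)\ge U_0$ if $\ell\ge0$. Both quantities are at most $U$, because $d(H,S)=d(H,\partial D)=0$. This proves (a).

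(b) A minimizing path from $S$ to $H$ cannot touch $\partial D$, since that would give $R\le W$. It is therefore an orbit.

The forward integral curve of a point $y\in\partial\Gamma$ stays in $\bar\Gamma$, where $d(\cdot,S)=0$. If it meets $\partial D$, then $d(S,y)\ge R$. Otherwise it tends to $H$, and $U(y)=0$. Every path from $x\in\Gamma$ to $\partial D$ meets $\partial\Gamma$, so
$$d(S,x)+d(x,\partial D)\ge\min\{R,\ d(S,x)+U(x)\}.$$
This gives the inequality and its equality case. Also $d(S,\cdot)\ge W$ on $\partial\Gamma$, whereas $d(S,\cdot)<W$ on an MPEP. So the MPEPs lie in $\Gamma$.

(c) This argument is classical; cf. [17]. With $M=Du(S)$, the unstable subspace at $(S,0)$ is $x=(\int_0^\infty e^{tM}e^{tM^T}dt)\,p$. This gives $V$ near $S$, with $\nabla^2V(S)>0$.

A vertical tangent vector at a point of an MPEP would give a nonzero Jacobi field that decays as $t\to-\infty$ and vanishes at that point. Its extension by zero would be a null vector of the nonnegative second variation, and hence $C^1$. This is impossible, so the manifold is a graph. Distinct MPEPs are disjoint, since a minimizer has no corners.

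The function $V$ is the action of an orbit from $S$. Thus $V\ge d(S,\cdot)$ and $V+U\ge W$, with equality on the MPEP. The kernel of $\nabla^2(V+U)$ corresponds to the common tangent vectors of the two invariant manifolds, and (H3) applies.

(d) A loop must leave a fixed ball about $H$, on whose boundary $d(H,y)+d(y,H)\ge\delta$. So $A_0>0$.

Suppose a sequence of instanton actions decreased strictly to $W$. A subsequence of these instantons would converge to an MPEP. Having come close to $H$, they could not afford to leave the ball again, so they would lie in the local stable manifold. By the transversality in (H3) they would coincide with the MPEP. So $A_1>0$. ∎

### C. Growth of the WKB coefficients

Near $H$ we use the error-function ansatz (cf. [18,5])
$$h=\Phi(\ell\sqrt z)+\epsilon^{1/2}e^{-zU}c,\tag{5}$$
where $\Phi$ is the standard normal distribution function. This defines $c$. By Lemma 1(a), the equation $Lh=k$ becomes
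$$Qc=g_0+z^{1/2}e^{zU}k,\qquad g_0=-\Delta\ell/\sqrt{8\pi},\tag{6}$$
where
$$Q=\tfrac\epsilon2\Delta+X\cdot\nabla-q,\tag{7}$$
with $X=u-\nabla U$ and $q=\frac12\Delta U$. Note that $q(H)=\lambda$.

Near $S$ we have $L^*(ae^{-zV})=e^{-zV}Qa$, now with $X=-u-\nabla V$ and $q=\operatorname{div}u+\frac12\Delta V$. Here $q(S)=0$, because $DX(S)$ has the same eigenvalues as $Du(S)$.

In both cases $X$ has a hyperbolic sink. We place it at $0$, write $M=DX(0)$, and use a Euclidean norm in which $\langle Mx,x\rangle\le-2\mu|x|^2$ for some $\mu>0$. Balls in this norm are written $O_r$.

**Lemma 2.** *Let $g$ be analytic. If $q(0)>0$, then $Qc=g$ has a formal solution $\sum c_j\epsilon^j$ with $|c_j|\le C^{j+1}j!$ on a fixed complex neighborhood of $0$. If $q(0)=0$, the same holds for $Qc-\kappa=g$, $c(0)=0$, where the series $\kappa(\epsilon)$ is also unknown.*

*Proof.* Let $c_{jm}$ be the homogeneous part of $c_j$ of degree $m$, and let $|c_{jm}|$ be its supremum on the complex unit ball. For $i=0,1$ put
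$$\|c\|_i=\sum_{j,m}(m+1)^i\,|c_{jm}|\,r^{m+3j}(m+2j+1)^{-j}.$$
In degree $m$, the inverse of $Mx\cdot\nabla-q(0)$ is $g\mapsto-\int_0^\infty e^{-q(0)t}g(e^{tM}x)\,dt$, which has norm at most $C/(m+1)$. (If $q(0)=0$, degree zero is absorbed by $\kappa$.) So the inverse is bounded from $\|\cdot\|_0$ to $\|\cdot\|_1$, uniformly in $r$.

Cauchy's inequality gives $|\nabla c_{jm}|\le Cm|c_{jm}|$. The operator $\epsilon\Delta$ preserves $m+2j$, and the remaining terms of $Q$ raise $m$. So all these terms have norm $O(r)$ from $\|\cdot\|_1$ to $\|\cdot\|_0$. For small $r$ a Neumann series gives $c$. The bound on $|x|\le r/e$ follows from $e^{-m}(m+2j+1)^j\le e^{2j+1}j!$. ∎

An *analytic symbol* [14] is a function of the form $z\int_0^\delta e^{-z\sigma}\tilde a(x,\sigma)\,d\sigma$, with $\tilde a$ analytic, up to an exponentially small error. A series with the bounds of Lemma 2 defines one, through $\tilde a=\sum a_j\sigma^j/j!$. Formal identities then hold up to exponentially small errors.

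Analytic symbols are closed under products, and under reciprocals when the leading term is nonzero. They are also closed under Laplace's method [14]: if an analytic phase on $\mathbb R^m$ has a nondegenerate minimum with value $0$, the local Laplace integral of an analytic symbol is $\epsilon^{m/2}$ times an analytic symbol.

At $S$, Lemma 2 with $g=q$ gives a symbol $a=1+c$ with $L^*(ae^{-zV})=\kappa e^{-zV}$ formally. Integration against a cutoff shows that $\kappa=0$.

The bounds on the $a_j$ persist along the MPEPs. Choose analytic coordinates $(t,y)$ in which $u+\nabla V=\partial_t$, and divide by $a_0$. The transport equations become $\partial_ta_j=\mathcal Da_{j-1}$, with $\mathcal D$ of second order. Suppose the bounds hold for $t=0$, $|y|<\eta$. Induction then gives $|a_j|\le C^{j+1}(j/\theta)^j$ on the complex set $|t|/t_1+|y|/\eta<1-\theta$. Indeed, Cauchy's inequality costs a factor $C(j/\theta)^2$, and integration in $t$ regains $\theta/j$. The step $t_1$ does not depend on $\eta$, so finitely many steps cover any compact arc.

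After normalizing $a$, we obtain a function defined near $S$ and near any such arc, with
$$\rho=z^{n/2}ae^{-zV},\qquad L^*\rho=O(e^{-z(V+\delta)}),\qquad\int\rho\,dx=1+O(e^{-\delta z}).\tag{8}$$
Its leading coefficient is positive, and $a_0(S)=(2\pi)^{-n/2}\sqrt{\det\nabla^2V(S)}$.

### D. Complex noise strength

We now show that $h$ and $k$ have inverse Laplace transforms in $z$.

Let $\mathcal L$ be the class of functions $F(x,z)$ that are smooth in $x$ and holomorphic in a half-plane $\operatorname{Re}z>C$, with each $C^m$ norm $O(|z|^{N_m}e^{C\operatorname{Re}z})$. Such an $F$ is the Laplace transform of a distribution $\hat F(x,s)$ whose support is bounded below in $s$.

For continuous $G$, we say that $F$ has *weight* $G$ if $\hat F=0$ on $\{s<G(x)\}$. This is equivalent to
$$\|e^{zG}F\|_{L^2}=O(e^{\eta z})\quad\text{for every }\eta>0,\text{ as }z\to+\infty\text{ on the real axis}.\tag{9}$$
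To see this, localize in $x$, apply the Phragmén–Lindelöf principle in the two quadrants, and use the Paley–Wiener theorem. The bound (9) then holds pointwise for all derivatives.

A function of large real $z$ is *representable* if, for every $N$, it differs from an element of $\mathcal L$ by $O(e^{-Nz})$ in each $C^m$ norm. By (9), it has a well-defined transform $\hat F$, and the equivalence above persists.

Call a Lipschitz function $G$ *admissible* if $\mathcal H(x,-\nabla G)\le0$ almost everywhere. Constants are admissible, and so is $d(\cdot,K)+\text{const}$ for any compact set $K$. The minimum of admissible functions is admissible.

**Lemma 3.** *Let $m\in C_c^\infty(D)$ be nonnegative, and positive at $S$ and $H$. The inverse of $L-zm$ with Dirichlet conditions maps $\mathcal L$ to $\mathcal L$, and preserves every admissible weight.*

*Proof.* Extend $u$ smoothly with compact support, and extend $m$ so that it is positive outside $\bar D$. Let $\phi_t$ be the flow of $u$. By (H1), for large $t_1$ the average $\bar m(x)$ of $m(\phi_tx)$ over $[0,t_1]$ is positive on $\bar D$. The function
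$$f_0(x)=-\eta\int_0^{t_1}(1-t/t_1)\,m(\phi_tx)\,dt$$
satisfies $u\cdot\nabla f_0=\eta(m-\bar m)$. So $\mathcal H(x,\nabla f_0)<m$ on $\bar D$ for small $\eta$. If $G$ is admissible and $0<\theta\le1$, convexity shows that $f=\theta f_0-(1-\theta)G$ satisfies $m-\mathcal H(x,\nabla f)\ge\delta_\theta>0$.

For $v\in H^1_0(D)$, integration by parts gives
$$-\operatorname{Re}\int\bar v\,e^{-zf}(L-zm)(e^{zf}v)=\frac{\operatorname{Re}\epsilon}2\int|\nabla v|^2+\int\Big[\tfrac12\operatorname{div}u+\operatorname{Re}z\,\big(m-\mathcal H(x,\nabla f)\big)\Big]|v|^2 .$$
The cross term $\nabla f\cdot(v\nabla\bar v-\bar v\nabla v)$ drops out because it is imaginary.

For large $\operatorname{Re}z$, the Lax–Milgram theorem gives a holomorphic inverse with $\|e^{-zf}(L-zm)^{-1}e^{zf}\|_{L^2\to L^2}\le C$. Elliptic regularity gives the higher norms, at a cost polynomial in $|z|$. Now let $\theta\to0$ and use (9). ∎

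**Lemma 4.** *Let $Q$ have the form (7), with a hyperbolic sink of $X$ at $0$, and with $q(0)>0$ or $q\equiv0$. There are a ball $O$, an integer $N$, and operators $\mathcal R(z):H^N(\mathbb R^n)\to H^N(O)$, holomorphic and uniformly bounded for $\operatorname{Re}z>C$, with the following properties.*

*(a) If $q(0)>0$, then $Q\mathcal Rg=g$ on $O$, and $\mathcal RQc=c$ for $c\in C_c^\infty(O)$. For each small $r$, on functions vanishing in $O_r$, the norm of $\mathcal R(z)$ into $H^N(O_{r/2})$ is $O(e^{-\delta\operatorname{Re}z})$.*

*(b) If $q\equiv0$, then $(\mathcal Rg)(0)=0$ and $Q\mathcal Rg=g+\kappa(g)$ on $O$. Here $\kappa$ is a uniformly bounded functional, holomorphic in $z$.*

*Proof.* Modify the coefficients outside a small ball $O$ so that $X-Mx$ and $q-q(0)$ are supported in a larger ball $O'$. We can arrange that $\langle DX\,v,v\rangle\le-\mu|v|^2$ and $q\ge q(0)/2$ everywhere.

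Solve $\partial_tc=Qc$ with $c|_{t=0}=g$. Since $\operatorname{Re}\epsilon>0$, this problem is parabolic, and in the coordinates $e^{tM}x$ its coefficients are bounded on finite time intervals. So it is well posed in $H^N$, holomorphically in $z$.

Put $E=\|\nabla^Nc\|_{L^2(\mathbb R^n)}$. Put $Y=\sup_{O'}|c|$ in case (a), and $Y=\sup_{O'}|\nabla c|$ in case (b). For large $N>n/2+3$,
$$\dot E\le-E+CY,\qquad\dot Y\le-\delta Y+C|\epsilon|(E+Y).\tag{10}$$

For the first inequality, differentiate the equation $N$ times and pair it with $\nabla^N\bar c$. The Laplacian contributes a nonpositive real part, whatever the argument of $\epsilon$. The other terms of order $N$ contribute at most $(-\mu N+\frac12\sup|\operatorname{div}X|)E^2$. The lower-order terms are supported in $O'$, and are controlled by interpolation between $E$ and $Y$.

For the second inequality, integrate the equation for $c$, or for $\nabla c$, along the flow of $X$, which preserves $O'$. The Laplacian is treated as a source and bounded by Sobolev's inequality.

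For small $|\epsilon|$, (10) gives exponential decay of $E$ and $Y$, uniformly in $z$. In case (a) take $\mathcal Rg=-\int_0^\infty c\,dt$. In case (b) take $\mathcal Rg=-\int_0^\infty[c-c(t,0)]\,dt$ and $\kappa(g)=-\lim_{t\to\infty}c(t,0)$. This limit exists because $\partial_tc(t,0)=\frac\epsilon2\Delta c(t,0)$. The stated identities follow on integrating $\partial_tc=Qc$.

Finally, in case (a) and for real $z$, the function $\psi=e^{\eta z(|x|^2-r^2)}$ satisfies $Q\psi\le-\frac14q(0)\psi$ if $\eta$ is small. If $g=0$ on $O_r$, the maximum principle gives $|\mathcal Rg|\le C\psi\sup|g|$, which is exponentially small on $O_{r/2}$. The Phragmén–Lindelöf principle gives the stated bound in the half-plane. ∎

**Lemma 5.** *Let $\beta\ge0$ be smooth and equal to $1$ near $S$. Let $G$ be admissible, constant near $S$, and equal to $U+\mathrm{const}$ near $H$, with $G\le G(S)$ on $\operatorname{supp}\beta$. If $g$ is representable with weight $G$, then the solution $(v,\kappa)$ of*
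$$Lv-\kappa\beta=g,\qquad v(S)=0,\qquad v|_{\partial D}=0\tag{11}$$
*is representable, and $v$ and $\kappa$ have weights $G$ and $G(S)$.*

*Proof.* For real $z$, the maximum principle bounds the Dirichlet inverse $L^{-1}$ by $e^{Cz}$. Also $|L^{-1}\beta(S)|\ge\delta$, since the process stays near $S$ for a unit time with high probability. So (11) has a unique solution, of size $O(e^{Cz})$ times the data. It therefore suffices to take $g\in\mathcal L$, and to solve (11) in $\mathcal L$ up to a residual of arbitrarily large weight.

Choose $r$ so small that on the balls $O_{3r}$ about $S$ and $H$, Lemma 4 applies and $G,\beta$ have their stated forms. At $H$ we use the operator in (6), and at $S$ we use $Q=L$. Let $\chi_S,\chi_H$ equal $1$ near the balls $\bar O_r$ and be supported in $O_{2r}$. Take $m=m_S+m_H$ as in Lemma 3, supported in the balls $O_{r/2}$. Put
$$v_0=(L-zm)^{-1}g,\qquad\kappa=-\kappa_S(zm_Sv_0),$$
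$$v=v_0-\chi_He^{-zU}\mathcal R_H(ze^{zU}m_Hv_0)-\chi_S\big[\mathcal R_S(zm_Sv_0)+v_0(S)\big].$$
By the two lemmas and interior elliptic regularity, $v$ and $\kappa$ lie in $\mathcal L$, with weights $G$ and $G(S)$. The side conditions in (11) hold. The residual consists of commutators with the cutoffs and the term $\kappa(\chi_S-\beta)$. It has weight $G$ and vanishes on both balls $O_r$.

Now suppose that $g$ itself vanishes on both balls. Define $G'$ by adding $\eta(r^2-|x|^2)$ to $G$ inside each. For small $\eta$ this weight is admissible, because $u-\nabla G=X$ there and $\langle X,x\rangle\le-\mu|x|^2$. Since $g$ has weight $G'$, so does $v_0$.

The residual depends on $v_0$ only through its values in the balls $O_{r/2}$. It therefore has weight $G+\delta$, with $\delta=\frac34\eta r^2$. Each further repetition gains another $\delta$. ∎

We apply Lemma 5 twice. First write $h=\beta_0+v$, where $\beta_0=1$ on $\partial D$ and $\beta_0$ is supported in $\{d(\cdot,\partial D)\le\eta\}$. Use $\beta=1$, $g=-L\beta_0$, and
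$$G=\min\{d(\cdot,\partial D),\ W-2\eta,\ U-\eta\}-\eta .$$
Next write $1-h=\beta+v$, with $\beta$ supported in $\Gamma$. Use $g=-L\beta-k(1-\beta)$, $\kappa=-k$, and
$$G=\min\{d(\cdot,S),\ W,\ U-\eta\}.$$
Letting $\eta\to0$ in each case, we find that $h$ and $k$ are representable, and that
$$k,\quad h,\quad 1-h\qquad\text{have weights}\qquad W,\quad\min\{d(\cdot,\partial D),W\},\quad\min\{d(\cdot,S),W\}.\tag{12}$$

### E. Singularities in the Borel variable

Let $\mathsf h(x,s)$ and $\mathsf k(s)$ be the transforms of $\epsilon^{1/2}h$ and $\epsilon^{1/2}k$. By (4),
$$P\mathsf h=\mathsf k'(s),\qquad P=\tfrac12\Delta+u\cdot\nabla\,\partial_s .$$
We need three facts about the analytic wavefront set $WF_A$.

**(M1)** If $P$ has analytic coefficients, then $WF_A(v)\subset\operatorname{Char}P\cup WF_A(Pv)$ [19, Theorem 8.6.1].

**(M2)** Suppose also that the principal symbol is real. Consider a bicharacteristic that avoids $WF_A(Pv)$, and on which the frequency gradient of the symbol does not vanish. It is either contained in $WF_A(v)$ or disjoint from it [20].

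**(M3)** If two distributions have no opposite singular covectors, then the singular covectors of their product are among those of the factors and their sums. Integration in $x$, over a compact support, retains only covectors with zero $x$-component [19, Section 8.5].

The symbol of $-P$ is $\frac12|\xi|^2+\omega\,u\cdot\xi$, where $\omega$ is dual to $s$. By (M1), every singular covector of $\mathsf h$ has $\omega\ne0$, and $p=\xi/\omega$ satisfies $\mathcal H(x,p)=0$. We record such covectors as triples $(x,p,s)$. The bicharacteristics are the orbits, together with
$$\dot s=-\tfrac12|p|^2 .$$

Let $\Sigma$ be the closure of $WF_A(\mathsf h)\setminus\{p=0,\ s=0\}$. The source $\mathsf k'$ is singular only where $p=0$ and $s\ge W$. So by (M2), $\Sigma$ is invariant along orbits on which $p\ne0$ or $s<W$. Put
$$\Theta(x)=\min\{W,\ \max(d(x,\partial D),\,d(x,S))\}.$$
By (12), on $\{s<\Theta\}$ the distribution $\mathsf h$ is locally either $0$ or $(\pi s)_+^{-1/2}$. Hence
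$$s\ge\Theta(x)\ge0\quad\text{on }\Sigma.\tag{13}$$

Follow an orbit in $\Sigma$ forward in time. If it never reaches $\partial D$, then by (13) its action is finite. Any two of its limit points then satisfy $d(x,y)=d(y,x)=0$, so it converges to $S$ or to $H$. Convergence to $S$ requires $p\equiv0$, since the stable manifold of $(S,0)$ lies in $\{p=0\}$. It also requires $s\ge\Theta(S)=W$.

Near $H$, (12) and Lemma 1(a) show that the function $c$ in (5) has weight $0$. Let $w(x,\sigma)$ be the transform of $\epsilon c$. Then (5) reads
$$\mathsf h=(\pi s)^{-1/2}\big[\tfrac12\,1_{s>U}+1_{\ell>0}\,1_{0<s<U}\big]+w(x,s-U(x)).\tag{14}$$
The next lemma says that the saddle emits no singularity for $0<s<A_0$.

**Lemma 6.** *For each $A<A_0$ there is a ball $O$ about $H$ such that $w$ is analytic on $O\times[0,A)$. For small $\sigma\ge0$, $w=\sum c_j\sigma^j/j!$, where $\sum c_j\epsilon^j$ is the formal solution of $Qc=g_0$.*

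*Proof.* We work in balls on which $A+U<W$.

*Step 1: no singularity returns to $H$.* We claim that for small $r$, every point of $\Sigma$ with $x\in O_{3r}$ and $s\le A+U(x)$ has $p=-\nabla U(x)$.

Otherwise there are such points off the local stable manifold, with $x\to H$. Their forward orbits reach the boundary of a fixed small ball after times tending to infinity. A limit of the exit points lies on an orbit in $\Sigma$ that issues from $H$, with $s\le A$ throughout. There are three cases.

- If this orbit reaches $y\in\partial D$, then (13) gives $A\ge d(H,y)+\Theta(y)\ge\min(W,R-W)$.
- If it tends to $S$, then $A\ge W$.
- If it tends to $H$, it is a loop of action at most $A$.

Each case contradicts $A<A_0$.

*Step 2: a delayed estimate.* Put $c^{(j)}=z^j\big(c-\sum_{i<j}c_i\epsilon^i\big)$, and let $w_j$ be the transform of $\epsilon c^{(j)}$. Then $w_0=w$ and $w_{j+1}=\partial_\sigma w_j-c_j\delta_0(\sigma)$, where $\delta_0$ is the Dirac mass.

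By (6), $Qc^{(j)}=g_j$, with $g_j=-\frac12\Delta c_{j-1}$ for $j\ge1$, apart from a term whose transform vanishes for $\sigma<A$. With $\chi=\chi_H$, Lemma 4(a) gives, apart from such a term,
$$\chi c^{(j)}=\mathcal R(\chi g_j)+\mathcal R[Q,\chi]c^{(j)}.$$
The commutator vanishes on $O_r$. Plancherel's theorem and the delay in Lemma 4(a) therefore give, for $0\le\sigma_1\le A-\delta$,
$$\|w_j\|_{L^2(\sigma<\sigma_1+\delta;\,H^N(O_{r/2}))}\le C\|g_j\|_{H^N(O_{2r})}+C\|w_j\|_{L^2(\sigma<\sigma_1;\,H^{N+1}(O_{2r}))}.\tag{15}$$
The constants $C$ and $\delta$ do not depend on $j$ or $\sigma_1$. By Lemma 2, the first term on the right is at most $C^{j+1}j!$.

Suppose the second term obeys such a bound too. Then on $O_{r/2}\times[0,\sigma_1+\delta)$ the function $w$ is analytic in $\sigma$, uniformly in $x$, and $\partial_\sigma^jw|_{0+}=c_j$. Uniform analyticity in $\sigma$ excludes singular covectors with $\omega\neq0$, and (M1) excludes the rest. So $w$ is jointly analytic there.

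*Step 3: induction.* For $\sigma_1=0$ the second term in (15) vanishes. Applying this with a fixed radius proves the last assertion of the lemma on a fixed ball. Now take $r$ as in Step 1, with $O_{3r}$ inside that ball.

Suppose $w$ is analytic on $O_{3r}\times[0,\sigma_2)$. Step 2 applies for every $\sigma_1<\sigma_2$, and gives analyticity on $O_{r/2}$ for $\sigma<\min(\sigma_2+\delta,A)$.

By Step 1, any singularity over $O_{3r}$ with $0<\sigma<A$ lies on the stable manifold. There $\sigma=s-U$ is constant along the flow, and the flow enters $O_{r/2}$. So $w$ is analytic on all of $O_{3r}$ for the same range of $\sigma$. Finitely many steps reach $A$. ∎

**Lemma 7.** *If $\mathsf k$ is not analytic at $s_0\in(W,W+A_0)$, then $s_0$ is the action of an instanton.*

*Proof.* Cut off the function $\rho$ of (8) to a neighborhood of $S$. For $\sigma<\delta$, its transform is
$$\hat\rho=\sum_ja_j(x)\,\frac{(\sigma-V)_+^{\,j-n/2-1}}{\Gamma(j-n/2)}.$$
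This is a $\sigma$-derivative of finite order of $(\sigma-V)_+^\nu$ times an analytic function, with $\nu=0$ or $\frac12$. Its singular covectors are therefore multiples of $d\sigma-dV$, located on $\sigma=V(x)$. By (8) and (9), for $\sigma<\delta$,
$$\tfrac12\Delta\hat\rho=\partial_\sigma\operatorname{div}(u\hat\rho),\qquad\int\hat\rho\,dx=\delta_0(\sigma).$$

Let $\theta(\sigma)$ be smooth, equal to $1$ near $(-\infty,0]$ and to $0$ near $[\delta,\infty)$. Convolve $P\mathsf h=\mathsf k'$ in $s$ with $\theta\hat\rho$, and integrate by parts in $x$. This gives
$$\mathsf k'(s)=-\iint\theta'(\sigma)\operatorname{div}(u\hat\rho)(x,\sigma)\,\mathsf h(x,s-\sigma)\,dx\,d\sigma .\tag{16}$$
Here $-\theta'$ is an arbitrary test function on $(0,\delta)$ of integral $1$. Hence, for $0<\sigma<\delta$,
$$\mathsf k'(\sigma+s)=\int\operatorname{div}(u\hat\rho)(x,\sigma)\,\mathsf h(x,s)\,dx .$$

Where $\sigma+s=s_0$, the left side has a singular covector proportional to $d\sigma+ds$. The two factors on the right have no opposite singular covectors, since those of the first have a nonzero $d\sigma$ component and those of the second do not. By (M3), there is a point $x$ with $V(x)=\sigma$ and
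$$(x,\ \nabla V(x),\ s_0-\sigma)\in\Sigma .$$
This point has $p\ne0$, and its orbit issues from $S$ with $s=s_0$.

If the orbit reached $y\in\partial D$, we would have $s_0\ge d(S,y)+\Theta(y)\ge\min(2W,R)\ge W+A_0$. So it is an instanton, of some action $I\ge W$. Near $H$ it has $s-U=s_0-I\in[0,A_0)$. By (14) and Lemma 6, $s_0=I$. ∎

### F. The escape rate

It remains to find $\mathsf k$ near $s=W$. We do this by computing a flux for real $z$.

On each MPEP $\gamma$ choose a point $x_\gamma$ close to $H$. By Lemma 1, $\ell(x_\gamma)<0$. So near $x_\gamma$, (14) and Lemma 6 give $h=\epsilon^{1/2}be^{-zU}$, where $b$ is an analytic symbol with
$$b_0=c_0+\frac1{\sqrt{2\pi}\,|\ell|}>0 .$$

Let $\Omega\subset\Gamma$ be a small neighborhood of $S$, together with thin tubes about the MPEPs. Each tube is closed off by the normal hyperplane at $x_\gamma$. With $\nu$ the outer normal, Green's identity reads
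$$k\int_\Omega\rho-\int_\Omega hL^*\rho=\int_{\partial\Omega}\Big[\tfrac\epsilon2(\rho\,\partial_\nu h-h\,\partial_\nu\rho)+(u\cdot\nu)\rho h\Big].$$
By (8), (12) and Lemma 1(b), the left side is $k+O(e^{-z(W+\delta)})$. The part of $\partial\Omega$ away from the points $x_\gamma$ also contributes $O(e^{-z(W+\delta)})$.

Near $x_\gamma$ the integrand is $z^{(n-1)/2}e^{-z(V+U)}$ times an analytic symbol. At $x_\gamma$ we have $\nabla V=-\nabla U=p$, so the leading term of this symbol is $|\dot x|a_0b_0$. By Lemma 1(c), the phase has a nondegenerate minimum $W$ on the hyperplane. Therefore $ke^{zW}$ is an analytic symbol, with leading term
$$k_0=\frac1{t_0}=\sum_\gamma\frac{(2\pi)^{(n-1)/2}\,|\dot x|\,a_0b_0}{\sqrt{\det_\perp\nabla^2(V+U)}}\bigg|_{x_\gamma}>0.\tag{17}$$
All its coefficients are determined by $u$ near the closures of the MPEPs.

Combining this with Lemma 7, we get $\mathsf k(W+s)=s^{-1/2}f(s)$, with $f$ analytic on $[0,A_*)$. The transform of $\epsilon ke^{zW}$ is the convolution of this function with $(\pi s)^{-1/2}$, namely
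$$B_k(s)=\pi^{-1/2}\int_0^1[\theta(1-\theta)]^{-1/2}f(\theta s)\,d\theta .$$
It is analytic on $[0,A_*)$, and $B_k(0)=k_0$. Define $B$ by the Volterra equation
$$k_0B(s)+\int_0^sB_k'(s-\sigma)B(\sigma)\,d\sigma=1.\tag{18}$$

Fix $A<A'<A_*$. Iteration of (18) converges on a convex complex neighborhood of $[0,A']$, so $B$ is analytic there. By (9), $ke^{zW}=z\int_0^{A'}e^{-zs}B_k\,ds+O(e^{-Az})$. By (18), $B_k*B=s$, so the product of this expression with $z\int_0^{A'}e^{-zs}B\,ds$ is $1+O(e^{-Az})$.

This proves (3), since the range $A<s<A'$ contributes $O(e^{-Az})$. Watson's lemma gives (2), with $t_j=B^{(j)}(0)$. The statement about $T(x)=\tau(1-h(x))$ follows from (12). Theorem 1 is proved. ∎

## III. Explicit Examples

We first recover the frequency factor. Let $u$ be planar and symmetric about the $x$-axis, with a unique MPEP along the axis and $H$ at the origin. Write $\lambda_x,\lambda_y$ for the eigenvalues of $Du$, and $u_1=\partial_yu_y(x,0)$.

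The transport equation gives $a_0=K\sqrt{\lambda_x(S)\lambda_y(S)}/\pi$, where $K(S)=1$ and $\dot K/K=-u_1-\frac12V_{yy}$, as in Ref. [1]. Both $V_{yy}$ and $-U_{yy}$ solve the transverse Riccati equation. So $Y=V_{yy}+U_{yy}>0$ satisfies $\dot Y=-Y^2+2(U_{yy}-u_1)Y$, and tends to $2|\lambda_y(H)|$ at the saddle. Letting $x_\gamma\to H$ in (17) gives
$$k_0=\frac{K(0)}{2\pi}\sqrt{|\lambda_x(S)|\,\lambda_x(H)}\,\sqrt{\frac{\lambda_y(S)}{\lambda_y(H)}} .$$
This is the prefactor of Ref. [1], halved because our boundary lies beyond the separatrix.

We now turn to the model of Ref. [1],
$$u_x=x-x^3-\alpha xy^2,\qquad u_y=-y-x^2y,\tag{19}$$
in the whole plane. Let $\tau_{\rm sep}$ be the MFPT from $S=(1,0)$ to the separatrix $x=0$. The MPEP is known to bifurcate at $\alpha=4$ [10].

**Theorem 2.** *For $0\le\alpha<4$, the Borel transform of the weak-noise series of $\tau_{\rm sep}$ is analytic on $[0,\frac12)$. Formula (3) holds for $\tau_{\rm sep}$, with $W=\frac12$ and every $A<\frac12$.*

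The series thus determines a time of order $e^{1/(2\epsilon)}$ to within an additive error $O(e^{\eta/\epsilon})$, for any $\eta>0$.

*Proof.* Put $\zeta=p_y-\alpha x^2y$. Hamilton's equations give
$$\dot y=\zeta-(1+x^2-\alpha x^2)y,\qquad\dot\zeta=(1+x^2-\alpha x^2)\zeta+\alpha x^2y\,[(4-\alpha)x^2+2\alpha y^2].$$
Hence
$$\frac d{dt}(y\zeta)=\zeta^2+\alpha x^2y^2\,[(4-\alpha)x^2+2\alpha y^2]\ge0 .$$
On an orbit joining two zeros of $u$, $y\zeta$ vanishes at both ends. So $\zeta\equiv0$ and $\alpha xy\equiv0$. Then $\dot y=-(1+x^2)y$, and boundedness forces $y\equiv0$.

There are therefore no loops. The only instanton is the segment of the axis, with action $2\int_0^1(x-x^3)\,dx=\frac12$. The same argument applies to the linearized equations, and shows that this instanton is nondegenerate.

Let $r^2=x^2+y^2$. Since $(x,y)\cdot u\le1-r^2$, we have $d(S,\cdot)\ge r^2/2-1$. So minimizers in the plane exist, and the least action from $S$ to $H$ is $\frac12$.

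Let $D$ be the disc $r<3$, with a closed disc of radius $\eta$ about $S'=(-1,0)$ removed. Condition (H1) holds, because $|y|$ decays along the flow. A path between $S$ and $S'$ crosses the $y$-axis, from which $H$ is reached at no cost. So it costs at least $\frac12$ in either direction, and $R\ge1-o(1)$ as $\eta\to0$. Theorem 1 therefore applies, with $A_*\to\frac12$ and with $B$ independent of $\eta$.

It remains to compare $\tau$ with $\tau_{\rm sep}$. We have $Le^{zr^2/2}\le Cze^z$, so by Dynkin's formula, exit from $D$ through $r=3$ has probability $O(e^{-2z})$. Comparison of the $x$-component with the case $\alpha=0$ bounds the MFPT to the separatrix by $O(e^z)$, from any starting point. So stopping at $r=3$ changes $\tau_{\rm sep}$ by $o(1)$.

From the separatrix, the process reaches $r=3$ or one of the $\eta$-discs about $S$ and $S'$ in mean time $e^{o(z)}$. This holds because one of these sets can be reached from any point at arbitrarily small action [2]. By symmetry the two discs are equally likely. On the disc about $S$, (12) gives $T=\tau(1+O(e^{-Az}))$ for small $\eta$. The strong Markov property now gives $\tau=\tau_{\rm sep}+\frac12\tau+O(\tau e^{-Az})$. ∎

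As a check, the first coefficient can be found in closed form. With $v=x^2$, the Riccati and transport equations combine into
$$v(1-v)F''-3vF'+(\alpha-1)F=0,\qquad F=K^{-2}.$$
The solution regular at $v=1$ is ${}_2F_1(1+\sqrt\alpha,1-\sqrt\alpha;3;1-v)$. Gauss's formula gives
$$K(0)^2=\tfrac12\,\Gamma(2+\sqrt\alpha)\,\Gamma(2-\sqrt\alpha),$$
and the series for $\tau_{\rm sep}$ begins with $\pi/(2K(0))$. Near $\alpha=1$ this gives $K(0)=1+\frac38(\alpha-1)+\cdots$, in agreement with Ref. [1].

## IV. Subdominant Instantons and the Limits of Resummation

The restriction $A<W$ cannot be removed. For the model (19) with $\alpha=0$, the $x$-motion is autonomous, and
$$\tau_{\rm sep}=2z\int_0^1e^{2z\phi(x)}\int_x^\infty e^{-2z\phi(x')}\,dx'\,dx,\qquad\phi=\tfrac14x^4-\tfrac12x^2 .$$
Expand the outer integral about $x=0$, and the inner one in the variable $x'^2-1$. They give the same series, and
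$$\tau_{\rm sep}\sim\frac\pi{\sqrt2}\,e^{z/2}\Big(\sum_je_j\epsilon^j\Big)^2,\qquad e_j=\frac{(4j)!}{32^j\,(2j)!\,j!}.$$
All coefficients are positive, and $(e_j/j!)^{1/j}\to2$. By Pringsheim's theorem and Theorem 2, the Borel transform is singular at $s=\frac12=W$.

The restriction $A<A_1$ is an effect of irreversibility. If $u=-\nabla\phi$, every instanton lies in the invariant graph $p=2\nabla\phi$ and has action $W$, so $A_1=\infty$. In general, instantons of larger action are a real obstruction, whether or not they pass through foci.

**Theorem 3.** *Assume (H1)–(H3) and $A_1<A_0$. Suppose that exactly one instanton $\gamma$ has action $I=W+A_1$, and that it is nondegenerate. Then (3) cannot hold, with $B$ analytic on $[0,A]$, for any $A>A_*$.*

*Proof.* If it did, reversing the last step of Section II F would make $\mathsf k$ analytic at $I$. We show that $\mathsf k$ is not even smooth there.

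Near the end of $\gamma$, (14) shows that $\mathsf h$ is conormal to $s=U(x)$, with the nonzero jump $c_0-1/(\sqrt{2\pi}\,\ell)$. We use the following standard result [21, Sections 5.3 and 6.1]. A microlocal solution of a homogeneous equation of real principal type that is Lagrangian at one point of a bicharacteristic remains so along it. Its principal symbol solves a homogeneous linear transport equation. In our case the symbol is therefore nonzero all along $\gamma$.

Focal points on $\gamma$ are isolated, because $\mathcal H$ is strictly convex in $p$. So there is a short arc of $\gamma$ near $S$ along which the stable manifold of $(H,0)$ is a graph $p=-\nabla\tilde U$, with $V+\tilde U=I$ on the arc. There $\mathsf h$ agrees microlocally with a compactly supported distribution $\mathsf h_1$, conormal to $s=\tilde U(x)$ and with nonvanishing symbol.

In (16), take $\theta'\le0$ supported in a small interval of values of $V$ on this arc. By the proof of Lemma 7, only singular covectors on $\gamma$ can affect smoothness at $s=I$. So we may replace $\mathsf h$ by $\mathsf h_1$.

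The Fourier transform in $s$ of the result is an oscillatory integral over $x$, with phase $\omega(V+\tilde U)$. The phase is critical exactly on $\gamma$, with value $I$, and is transversally nondegenerate. The leading amplitude is proportional to $\theta'(V)\,(u\cdot\nabla V)\,a_0$ times the symbol of $\mathsf h_1$. Since $u\cdot\nabla V=-\frac12|\nabla V|^2\ne0$, stationary phase gives a nonzero multiple of a power of $\omega$, times $e^{-i\omega I}$. Hence $\mathsf k$ is singular at $I$. ∎

## V. Summary and Conclusions

The Eyring formula with the Maier–Stein frequency factor is the value at the origin of a single analytic function $B$. For analytic drifts satisfying (H1)–(H3), the Laplace integral of $B$ gives the mean escape time with relative error $O(e^{-A/\epsilon})$, for every $A<A_*$. The Taylor coefficients of $B$ come from a local calculation along the MPEP. The threshold $A_*$ is global: it is set by the barrier, the boundary, the loops at the saddle, and the next instanton. Caustics do not enter.

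We have shown that the limits set by the barrier and by the next instanton can be true obstructions. We have not shown that every loop is one, and we have not located the complex singularities of $B$. Degenerate MPEPs, such as the one at $\alpha=4$, are not covered by Theorem 1, although Lemma 7 does not use their nondegeneracy.
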